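\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\peb}{\mathcal{M}}
\newcommand{\he}{\mathrm{he}}
\newcommand{\li}{\mathrm{li}}
\newcommand{\di}{\mathrm{di}}
\newcommand{\Req}{\textsc{$\pi$-Request}}

\title{A Short Proof of the Framework for Parameterized Subexponential-Time Algorithms for Weighted Problems in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many weighted problems that ask for $k$ vertices of a planar graph can be solved in $2^{\tO(\sqrt k)}n^{\Oh(1)}$ time, even when solutions are disconnected.
Bentert, Fomin, and Golovach~[arXiv~'26] captured this in a general framework theorem.
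Its proof is an intricate recursion on top of a separator lemma of Nederlof~[STOC~'20].

We give a short proof from the planar separator theorem.
We show how to compute, for any planar graph, $2^{\tO(\sqrt k)}\log n$ induced subgraphs of treewidth $\Oh(\sqrt{k\log k})$ such that every set of $k$ vertices lies in one of them.
For planar graphs, this removes both connectivity and randomness from the pattern-covering theorem of Fomin et al.~[SICOMP~'22].
The framework theorem then follows by dynamic programming over tree decompositions.
One of its four requirements turns out to be unnecessary, and its usual polynomial factor $n^{2.49}$ drops to $n^2\log^3 n$.
\end{abstract}

\section{Introduction}

Planarity often lowers the dependence on the solution size $k$ from $2^{\Oh(k)}$ to roughly $2^{\sqrt k}$.
Bidimensionality~\cite{DFHT05} explains this for problems whose answer is determined by the presence of a large grid minor.
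With weights or directed edges, a grid minor reveals little about the answer, and other tools are needed.

One such tool is the \emph{pattern-covering} theorem of Fomin, Lokshtanov, Marx, Pilipczuk, Pilipczuk, and Saurabh~\cite{FLMPPS22}.
It samples an induced subgraph of treewidth $\Oh(\sqrt k\log k)$ that contains any fixed \emph{connected} set of $k$ vertices with probability at least $1/(2^{\tO(\sqrt k)}n^{\Oh(1)})$.
Its proof rests on a duality between chains of separators and almost disjoint paths.

For disconnected solutions, later work turned from small separators to separators that contain few vertices \emph{of the solution}.
Nederlof~\cite{Ned20} used the same duality to turn a balanced cycle separator into a quasipolynomial number of candidates, one of which has this property.
Marx, Pilipczuk, and Pilipczuk~\cite{MPP26} extended this approach to $H$-minor-free graphs.
They sample an induced subgraph with a tree decomposition of width $\tO(k)$.
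With probability at least $1/(2^{\tO(\sqrt k)}n^{\Oh(1)})$, the subgraph contains the solution and each bag has $\tO(\sqrt k)$ solution vertices.

Bentert, Fomin, and Golovach~\cite{BFG26} built a deterministic framework for weighted problems in planar graphs on Nederlof's lemma.
Their main theorem says that a problem is solvable in subexponential parameterized time if its lookup tables can be merged along separators.
The proof uses three procedures.
They shrink the graph, the parameter, and the boundary of a subproblem, and solve the base case.
A potential function with tuned constants bounds the running time.
This leads to the following question.
\begin{quote}
Can weighted problems with disconnected solutions be reduced, by a simple argument, to ordinary dynamic programming on graphs of treewidth $\tO(\sqrt k)$?
\end{quote}
We show that they can.

\subsection{Our Results}

We give a new proof of the main theorem of~\cite[Theorem~2]{BFG26}.
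We state it as Theorem~\ref{thm:main} in Section~\ref{sec:framework}, after the necessary definitions.
If one merge takes $\Oh(\gamma(d)n^\rho)$ time, then the original bound is $2^{\tO(\sqrt d)}\gamma(d)n^{\max(2.49,\rho+\varepsilon)}$.
We obtain $2^{\tO(\sqrt d)}\gamma(d)n^\rho\log^3 n+\Oh(n^2)$, and we do not need the locality requirement R1.
The core of the proof also gives the following theorem, which to our knowledge is new.

\begin{theorem}\label{thm:cover}
Given an $n$-vertex planar graph $G$ and an integer $k\ge2$, one can deterministically compute in $2^{\Oh(\sqrt k\log^{3/2}k)}n\log^2 n$ time a family $\mathcal A$ of $2^{\Oh(\sqrt k\log^{3/2}k)}\log n$ vertex sets such that
\begin{itemize}
\item every set of at most $k$ vertices is contained in some $A\in\mathcal A$, and
\item every $A\in\mathcal A$ comes with a tree decomposition of $G[A]$ of width $\Oh(\sqrt{k\log k})$ with $\Oh(n)$ nodes.
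\end{itemize}
\end{theorem}

We use no lemma from~\cite{BFG26,FLMPPS22,MPP26,Ned20}.
In particular, we need neither the duality theorem nor flows, and the parameter never changes during the recursion.

\subsection{Our Methods}

Consider a long grid with $k$ rows and an unknown set $Z$ of $k$ vertices.
Let $L$ consist of every $\sqrt k$-th column.
For one of the $\sqrt k$ offsets, $L$ contains at most $\sqrt k$ vertices of $Z$.
The grid has a tree decomposition in which each bag consists of at most two columns of $L$ and $\Oh(\sqrt k)$ other vertices.
Colour the vertices with $\Oh(k)$ colours so that no bag contains a colour twice.
Now guess the colours that appear on $Z\cap L$, and delete the vertices of $L$ that have any other colour.
There are $k^{\Oh(\sqrt k)}$ guesses.
For the right one, $Z$ survives and each bag keeps $\Oh(\sqrt k)$ vertices.

To do the same in any $k$-outerplanar graph, we need a replacement for the offsets: a list of suitable sets $L$ that uses every vertex rarely.
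By repeatedly doubling the costs of used vertices, it suffices to find one \emph{cheap} set $L$ for given vertex costs.
This task no longer involves $Z$.

We build $L$ from paths of a shallow spanning tree.
If this tree is cut into $K$ subtrees, then some $\Oh(\sqrt K)$ paths to their roots form a balanced separator.
We give each vertex a \emph{price} such that no path towards the root costs more than the highest price on it.
We then separate the graph recursively, always cutting the tree at the $K$ vertices of highest price.
A step adds $\Oh(\sqrt K)$ paths to $L$, and on average it can charge them to $\Omega(K)$ vertices, each with a price that would pay for a whole path.

Several ingredients are known.
The separator in Lemma~\ref{lem:sep} is a form of the Voronoi separators of Marx and Pilipczuk~\cite{MP15}, and it is stated explicitly by Le~\cite{Le26}; we include a short proof.
Le's work on metric embeddings is the closest to ours in method.
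He also chooses roots so that the separator paths are cheap, and he uses multiplicative weights (see~\cite{AHK12}) to obtain a random balanced cut.
Separators that are cheap apart from a few outliers were studied by Dvo\v{r}\'ak~\cite{Dvo20}.
Growing a partition into tree paths so that each uncovered region touches few of them comes from Pilipczuk and Siebertz~\cite{PS21} and Dujmovi\'c et al.~\cite{DJMMUW20}.
Guessing the colours of a pattern is the standard way to use low-treewidth and centered colourings, as in~\cite{PS21}.
Our contribution is the pricing argument, which makes an entire decomposition cheap with no loss depending on $n$, and its use for pattern covering.

\section{Preliminaries}

Graphs are simple, input graphs have $n\ge2$ vertices, and logarithms have base $2$.
The notation $\tO$ hides factors polylogarithmic in the parameter.
We work on a word RAM.
For a function $c$ on vertices, we write $c(X)=\sum_{v\in X}c(v)$.

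A \textbf{\emph{separation}} of $G=(V,E)$ is a pair $(U_1,U_2)$ with $U_1\cup U_2=V$ and no edge between $U_1\setminus U_2$ and $U_2\setminus U_1$.
Its \textbf{\emph{separator}} is $U_1\cap U_2$.
A set $S$ \textbf{\emph{halves}} a set $W$ if each component of $G-S$ contains at most $|W|/2$ vertices of $W$.
Tree decompositions are rooted.
We write $X_u$ for the bag of a node $u$, and $Y_u$ for the union of the bags of $u$ and its descendants.

In a rooted forest, a \textbf{\emph{vertical path}} is the vertex set of the path from a vertex to one of its ancestors, possibly to itself.
It is a \textbf{\emph{root path}} if that ancestor is a root.
The first \textbf{\emph{layer}} of a plane graph consists of the vertices on the outer face.
The further layers are obtained by deleting it and repeating.
An embedding with at most $h$ layers, and a graph that has one, is \textbf{\emph{$h$-outerplanar}}.

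\subsection{Request Variants}

We recall the setting of~\cite{BFG26}.
A \textbf{\emph{request variant}} \Req{} comes with a constant integer $\alpha\ge1$.
An instance is a tuple $(d,G,B,x,S_\pi)$.
Here $G$ is an $\alpha d$-outerplanar graph and $S_\pi$ is problem-specific data such as weights.
The set $B\subseteq V(G)$ of \textbf{\emph{portals}} is divided into heavy, light, and discarded vertices $(B_\he,B_\li,B_\di)$, and the integer $x$ satisfies
\[
x\le\max(200\log^7d,1),\qquad |B_\he|\le40x\alpha\sqrt d,\qquad |B_\li|\le60x\alpha d\log d .
\]
Throughout, let
\[
\ell=20\alpha\sqrt d\log d .
\]
A \textbf{\emph{pebble set}} is a set $\peb\subseteq B_\he\cup B_\li$ with $|\peb\cap B_\li|\le x\ell$.
Each pebble set has a set $R_\pi(d,G,B,\peb,S_\pi)$ of \textbf{\emph{requests}}.
A solution for such a request has at most $d$ vertices, and those in $B$ are exactly $\peb$.
The task is to compute the \textbf{\emph{table}} that lists, for each pebble set and each of its requests, the optimum over all solutions or the fact that there is none.
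The optimum may be a maximum or a minimum.
The entries for one pebble set form a \textbf{\emph{row}}.

Three conventions are implicit in~\cite{BFG26}, and we make them explicit.
\begin{itemize}
\item[C1] The value $x$ and the division of $B$ into classes determine which rows are listed, but not their contents.
(The algorithms of~\cite{BFG26} reset $x$ and add vertices to a class regardless of their earlier class.)
\item[C2] Increasing $d$ keeps all existing entries.
(Algorithm~3 of~\cite{BFG26} copies its answers from a table for $4d^2$.)
We use this only when $d$ is below a constant.
\item[C3] Instances with a constant number of vertices are solved by brute force in constant time (as in Algorithm~1 of~\cite{BFG26}).
We use this only for at most six vertices.
\end{itemize}

\subsection{Results Used in the Proof}

The first result is the planar separator theorem in its usual form for treewidth.

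\begin{lemma}[\cite{LT79}; see \cite{Bod98}]\label{lem:lt}
Given a planar graph with $m$ vertices, a tree decomposition of width $\Oh(\sqrt m)$ can be computed in polynomial time.
\end{lemma}

The second is needed only if the input comes without an embedding.

\begin{lemma}[\cite{Kam07}]\label{lem:kammer}
An $h$-outerplanar embedding of an $h$-outerplanar graph can be computed in $\Oh(n^2)$ time.
\end{lemma}

We also use three textbook facts.
A planar graph can be embedded and triangulated in linear time.
For any tree decomposition and nonnegative vertex weights, one can find a bag whose removal leaves only components with at most half of the total weight, in time linear in the size of the decomposition.
These components can be arranged in two groups, each with at most two thirds of the total weight.

\section{The Framework}\label{sec:framework}

We now state the main theorem; its proof completes this section.
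The requirements are numbered as in~\cite{BFG26}, with R1 omitted.
As there, they concern arbitrary separations.

\begin{theorem}\label{thm:main}
Let \Req{} be a computable request variant, let $\rho\ge1$ be a constant, and let $\gamma\ge1$ be a non-decreasing computable function.
Suppose that for each instance $(d,G,B,x,S_\pi)$ with $n$ vertices, each of the following tasks takes $\Oh(\gamma(d)n^\rho)$ time.
\begin{itemize}
\item[R2] Given a pebble set $\peb$, list $R_\pi(d,G,B,\peb,S_\pi)$.
\item[R3] Given a separation $(U_1,U_2)$ of $G$, compute the restrictions $S_\pi[U_1]$ and $S_\pi[U_2]$.
\item[R4] Given are a pebble set $\peb$, a separation $(U_1,U_2)$ of $G$ whose separator is partitioned into $(C_\he,C_\li,C_\di)$ with $|C_\he|\le40\alpha\sqrt d$ and $|C_\li|\le60\alpha d\log d$, and the tables of
\[
\bigl(d,\,G[U_i],\,((B_\he\cup C_\he)\cap U_i,\,(B_\li\cup C_\li)\cap U_i,\,(B_\di\cup C_\di)\cap U_i),\,x+1,\,S_\pi[U_i]\bigr)
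\]
for $i=1,2$.
For each request of $\peb$, compute the optimum over the solutions that avoid $C_\di$ and have at most $\ell$ vertices in $C_\li$.
\end{itemize}
Then \Req{} can be solved deterministically in $2^{\tO(\sqrt d)}\gamma(d)n^\rho\log^3n+\Oh(n^2)$ time.
In particular, it can be solved in $2^{\tO(\sqrt d)}\gamma(d)n^{\max(2.49,\rho+\varepsilon)}$ time for every $\varepsilon>0$.
\end{theorem}

Section~\ref{sec:tools} provides separators and prices, and Section~\ref{sec:cheap} combines them into one cheap decomposition.
Section~\ref{sec:cover} turns this into a covering family.
Request variants return only in Section~\ref{sec:main}.

\subsection{Separators and Prices}\label{sec:tools}

We first find a balanced separator made of few root paths.
The reason it exists is that the dual edges that do not cross a spanning forest with $m$ roots form a tree plus $m-1$ edges.

\begin{lemma}[cf.\ \cite{Le26,MP15}]\label{lem:sep}
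There is an integer $\kappa$ with the following property.
Given a planar graph $H$, a rooted spanning forest $F$ of $H$ with $m$ roots, and a set $W\subseteq V(H)$, one can find in $m^{\Oh(1)}|V(H)|$ time at most $\kappa\sqrt m$ root paths whose union halves $W$.
\end{lemma}

\begin{proof}
Let $N=|V(H)|$.
If $N\le3$, take all root paths.
Otherwise, add edges to make $H$ a plane triangulation.
Let $D$ be its dual graph without the edges dual to $F$.
Since $F$ has no cycle, $D$ is connected.
By Euler's formula,
\[
|E(D)|-|V(D)|=(3N-6)-(N-m)-(2N-4)=m-2 .
\]
We compute a tree decomposition of $D$ of width $\Oh(\sqrt m)$.
While there is a vertex of degree one or two, delete it, and in the second case make its neighbours adjacent.
This preserves planarity and connectivity and does not increase $|E|-|V|$.
We end with a single vertex or with minimum degree three, and hence with at most $2m$ vertices.
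Apply Lemma~\ref{lem:lt}.
Then reinsert the deleted vertices in reverse order, each in a new bag together with its at most two neighbours.

Let each vertex of $W$ put weight $1$ on one incident triangle.
Choose a bag $X$ such that each component of $D-X$ has weight at most $|W|/2$.
Let $S$ be the union of the $\Oh(\sqrt m)$ root paths that start at corners of triangles in $X$.

We claim that for each $v\notin S$, all triangles at $v$ lie in one component of $D-X$.
We use induction from the leaves of $F$ upwards.
No triangle at $v$ is in $X$, and no child of $v$ is in $S$.
Consider two consecutive triangles around $v$, with common edge $vu$.
If $vu\notin F$, they are adjacent in $D$.
If $u$ is a child of $v$, they lie in one component by induction.
This covers all consecutive pairs in the cyclic order, except possibly the pair at the edge to the parent of $v$.
The claim follows.

Adjacent vertices share a triangle.
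So all vertices in one component of $H-S$ put their weight into one component of $D-X$, and $S$ halves $W$.
Each step above takes $m^{\Oh(1)}N$ time.
\end{proof}

A path can be expensive even if each of its vertices is cheap.
The next lemma lets a single vertex account for the path, while the total grows only by a factor logarithmic in the height of the tree.

\begin{lemma}\label{lem:price}
Let $T$ be a rooted tree on a set $V$ of $n$ vertices whose vertical paths have at most $h$ vertices, and let $c$ assign positive costs to $V$.
In $\Oh(hn\log n)$ time, one can compute positive \textbf{prices} $\varphi$ on $V$ such that
\[
\varphi(V)\le4\log(8h)\,c(V)
\qquad\text{and}\qquad
c(P)\le\max_{v\in P}\varphi(v)\quad\text{for every vertical path }P .
\]
\end{lemma}

\begin{proof}
We delete the vertices one at a time.
In each step, let $P$ be a vertical path of maximum cost in the remaining forest.
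Let $P'$ be the shortest bottom segment of $P$ with $c(P')\ge c(P)/2$, and let $v$ be the top vertex of $P'$.
Set $\varphi(v)=c(P)$ and delete $v$.
Every vertical path of $T$ is still a candidate in the step that first deletes one of its vertices.
This gives the second inequality.

For the first, let each $u\in P'$ with $c(u)\ge c(P)/(4h)$ pay $4c(u)$ in this step.
The other vertices of $P'$ cost at most $c(P)/4$ in total, so the payments add up to at least $c(P)=\varphi(v)$.
Suppose that $u\ne v$ pays.
After the deletion, $P'\setminus\{v\}$ is a most expensive vertical path in the tree containing $u$, by the maximality of $P$.
It costs less than $c(P)/2$, by the minimality of $P'$.
So the value $c(P)$ at least halves between two payments of $u$.
Whenever $u$ pays, this value lies between $c(u)$ and $4h\,c(u)$.
Hence $u$ pays at most $\log(8h)$ times.

For the running time, store at each vertex the maximum cost of a vertical path with this top vertex.
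Keep the roots, and the children of each vertex, in heaps ordered by these values.
A deletion changes at most $h$ values, and each vertex becomes a root at most once.
\end{proof}

\subsection{One Cheap Decomposition}\label{sec:cheap}

The next lemma is the heart of the proof.
It follows the usual top-down construction of a tree decomposition.
In each step, the vertices of highest price become roots, which keeps them out of $L$ in that step.

\begin{lemma}\label{lem:cheap}
Let $G=(V,E)$ be a planar graph with a rooted spanning tree $T$ whose vertical paths have at most $h$ vertices, where $h\ge2$.
Let $c$ assign positive costs to $V$, and let $p$ be a positive integer.
In $(hp)^{\Oh(1)}n\log n$ time, one can compute a set $L\subseteq V$ with $c(L)\le c(V)/p$ and a tree decomposition of $G$ with at most $n$ nodes and depth $\Oh(\log n)$, in which each bag has $\Oh(hp\log h)$ vertices, of which $\Oh(p\log h)$ are outside $L$.
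\end{lemma}

\begin{proof}
Compute the prices $\varphi$ of Lemma~\ref{lem:price}.
Put
\[
\lambda=8p\lceil\log(8h)\rceil,\qquad s=9\kappa^2(\lambda+4),\qquad K=\lambda s .
\]
Then $s=\Oh(p\log h)$ and $3\kappa\sqrt{K+4s}=s$.

\paragraph{Construction.}
We gradually cover $V$ by disjoint \emph{parts}.
Each part is a single vertex or a vertical path contained in $L$.
A \emph{region} is the vertex set of a component of the subgraph induced by the uncovered vertices.
We maintain that each region is adjacent to at most $4s$ parts.
Initially, $L$ is empty and the root of $T$ is the only part.

To process a region $R$, let $\mathcal N$ be the set of parts adjacent to it.
Let $Q$ consist of $K$ vertices of highest price in $R$, or let $Q=R$ if $|R|<K$.
Form a graph $H$ from $G[R]$ by adding one vertex for each part in $\mathcal N$, adjacent to the neighbours of that part in $R$.
This is a minor of $G$, so it is planar.
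The parent in $T$ of each $v\in R\setminus Q$ lies in $R$ or in a part of $\mathcal N$.
These parent edges form a spanning forest of $H$ with root set $Q\cup\mathcal N$, which has size at most $K+4s$.
Three applications of Lemma~\ref{lem:sep} give at most $s$ root paths whose union $S$ halves each of $\mathcal N$, $Q$, and $R$ in $H$.

Make each vertex of $S\cap Q$ a new part.
Then go through the root paths in any order, and remove from each its root and the vertices of earlier paths.
What remains, if anything, is a vertical path of $T$ inside $R\setminus Q$.
Make it a new part and add it to $L$.
Now $S$ consists of at most $2s$ old and new parts.

The \emph{children} of $R$ are the components of $G[R\setminus S]$.
A child lies in one component of $H-S$, and so do all parts of $\mathcal N\setminus S$ adjacent to it.
It is therefore adjacent to at most $2s+|\mathcal N|/2\le4s$ parts, as required.
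It also has at most $|R|/2$ vertices, and at most $|Q|/2$ of them are in $Q$.

\paragraph{The decomposition.}
Take one node for each region, with the child relation above.
Its bag is the union of the parts in $\mathcal N$ and the new parts.
Above the initial regions, add a node whose bag is the root of $T$.
Each edge lies in the bag of the step that covers the later of its endpoints.
Each part in a bag is either created there or contained in the parent's bag, so the bags containing it form a subtree.
Thus we have a tree decomposition.

A bag consists of at most $6s$ parts.
So it has at most $6sh$ vertices, and at most $6s$ of them are outside $L$.
Each step covers a new vertex and halves its region, so there are at most $n$ nodes and the depth is $\Oh(\log n)$.
Processing $R$ takes $K^{\Oh(1)}\sum_{v\in R}\deg(v)$ time.
Regions at the same depth are disjoint, which gives the running time.

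\paragraph{The cost of $L$.}
Let $\tau_R$ be the $K$-th highest price in $R$, or $0$ if $|R|<K$.
Processing $R$ adds at most $s$ vertical paths inside $R\setminus Q$ to $L$.
By Lemma~\ref{lem:price}, each costs at most $\tau_R$.
Hence $c(L)\le s\sum_R\tau_R$.

Fix $\tau>0$, and let $\nu_\tau(U)$ be the number of vertices in $U$ with price at least $\tau$.
Call $R$ \emph{rich} if $\tau_R\ge\tau$, that is, if $\nu_\tau(R)\ge K$.
We claim that a rich region $R$ contains at most $2\nu_\tau(R)/K-1$ rich regions, itself included.
Let $R_1,\dots,R_j$ be its rich children; the other children contain no rich region.
By induction, the number in question is at most
\[
1-j+\frac2K\sum_{i=1}^j\nu_\tau(R_i).
\]
For $j=0$, the claim follows from $\nu_\tau(R)\ge K$.
For $j=1$, it follows from $\nu_\tau(R_1)\le\nu_\tau(R)-K/2$, which holds because $R_1$ misses at least half of $Q$.
For $j\ge2$, it follows because the children are disjoint.

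So at most $2\nu_\tau(V)/K$ regions satisfy $\tau_R\ge\tau$.
Integrating over $\tau$ gives
\[
c(L)\le s\int_0^\infty\frac{2\nu_\tau(V)}K\,\mathrm d\tau=\frac2\lambda\,\varphi(V)\le\frac{c(V)}p .\qedhere
\]
\end{proof}

\subsection{Covering All Small Sets}\label{sec:cover}

We now repeat Lemma~\ref{lem:cheap}, each time making the vertices of $L$ more expensive.
The resulting sets play the role of the offsets in the grid example.

\begin{lemma}\label{lem:cover}
Let $h\ge2$, and let $G$ be given with an $h$-outerplanar embedding.
In $2^{\Oh(\sqrt h\log^{3/2}h)}n\log^2n$ time, one can compute a family $\mathcal A$ of $2^{\Oh(\sqrt h\log^{3/2}h)}\log n$ vertex sets such that every set of at most $h$ vertices is contained in a member of $\mathcal A$.
Each $A\in\mathcal A$ comes with a tree decomposition of $G$ with $\Oh(n)$ nodes, depth $\Oh(\log n)$, and width $h^{\Oh(1)}$, in which each bag has $\Oh(\sqrt{h\log h})$ vertices of $A$.
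\end{lemma}

\begin{proof}
Put a new vertex into each face and join it to all vertices on that face.
This gives a connected planar graph $G^+$ with $N=\Oh(n)$ vertices.
Every vertex of $G$ outside the first layer shares a face with a vertex of an earlier layer.
So a breadth-first search from the vertex in the outer face gives a spanning tree of $G^+$ whose vertical paths have at most $2h+1$ vertices.

Let $p=\lceil\sqrt{h/\log h}\,\rceil$ and $q=p\lceil\log N\rceil$.
Start with all costs equal to $1$.
In round $i=1,\dots,q$, apply Lemma~\ref{lem:cheap} to $G^+$ to get a set $L_i$ and a tree decomposition $\mathcal T_i$.
Then double the cost of each vertex in $L_i$.
The final total cost is at most
\[
N(1+1/p)^q\le Ne^{q/p}\le2^{3q/p}.
\]
Hence all costs have $\Oh(\log n)$ bits, and each vertex lies in at most $3q/p$ of the sets $L_i$.
By averaging, for every set $Z$ of at most $h$ vertices there is an $i$ with $|Z\cap L_i|\le3h/p$.

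Restrict all bags to $V(G)$, and let $w=h^{\Oh(1)}$ bound their size.
For each $i$, colour $V(G)$ with $w$ colours so that no bag of $\mathcal T_i$ contains a colour twice.
This can be done greedily from the root down.
For each set $\Gamma$ of at most $3h/p$ colours, add to $\mathcal A$ the set
\[
A=\{v\in V(G): v\notin L_i\text{ or the colour of $v$ is in }\Gamma\},
\]
together with $\mathcal T_i$.
Each bag has at most $\Oh(p\log h)+3h/p=\Oh(\sqrt{h\log h})$ vertices of $A$.
If $|Z\cap L_i|\le3h/p$ and $\Gamma$ is the set of colours on $Z\cap L_i$, then $Z\subseteq A$.
Finally, $|\mathcal A|\le q(w+1)^{3h/p}$, which gives the bounds on size and time.
\end{proof}

\subsection{Main Algorithm}\label{sec:main}

For each $A\in\mathcal A$, we discard all vertices outside $A$ and merge tables along the tree decomposition.
This is the standard dynamic program, which~\cite{BFG26} uses for constant $d$.
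Each separator has at most $\ell$ vertices that are not discarded, so R4 loses no solution and all tables are exact.
We only have to check that the subinstances respect the bounds on the number of portals.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(d,G,B,x,S_\pi)$ be the input, let $V=V(G)$, and let $h=\alpha d$.
By C2, we may assume that $d$ exceeds any fixed constant.
So assume that $d\ge256$ and that the bound $\Oh(\sqrt{h\log h})$ of Lemma~\ref{lem:cover} is at most $\ell$.
Compute $\mathcal A$ by Lemmas~\ref{lem:kammer} and~\ref{lem:cover}.
In each decomposition, replace every node with more than two children by a balanced binary tree of copies.
There are still $\Oh(n)$ nodes, and the depth is $\Oh(\log^2n)$.

Fix a pebble set $\peb$ and a set $A\in\mathcal A$ with $\peb\subseteq A$.
For each request of $\peb$, we will compute the optimum over the solutions inside $A$.
Every solution lies inside some such $A$, so the best values over all $A$ form the row of $\peb$.
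By C1, we may move the portals in $B\setminus\peb$ to the discarded class.
Let
\[
\Delta=(V\setminus A)\cup(B\setminus\peb)\qquad\text{and}\qquad\bar x=\lfloor200\log^7d\rfloor .
\]
Each bag of the decomposition for $A$ has at most $\ell$ vertices outside $\Delta$.

\paragraph{Pieces.}
A \emph{piece} is a pair $(U,W)$ with $U\cap\Delta\subseteq W\subseteq U\subseteq V$ and $|W\setminus\Delta|\le\bar x\ell$.
Its table is that of the valid instance
\[
\bigl(d,\,G[U],\,(\emptyset,\,W\setminus\Delta,\,U\cap\Delta),\,\bar x,\,S_\pi[U]\bigr).
\]
Every subset of $W\setminus\Delta$ is a pebble set.
So by C1, the table stays the same when $\bar x$ is replaced by $\bar x+1$.

Let $(U_1,U_2)$ be a separation of $G[U]$ whose separator $C$ lies in a bag.
\emph{Splitting} along it gives the two pairs $(U_i,(W\cup C)\cap U_i)$.
Suppose that both are pieces and that their tables are known.
Apply R4 with the partition $(\emptyset,C\setminus\Delta,C\cap\Delta)$, once for each pebble set.
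Every solution avoids $\Delta$, and $|C\setminus\Delta|\le\ell$.
Hence the result is exactly the table of $(U,W)$.

\paragraph{The first split.}
This split discards $\Delta$ and makes room for further portals.
Choose a bag $X$ that halves $\peb$.
Group the components of $G-X$ into two sides and add $X\cup\Delta$ to both.
This gives a separation $(V_1,V_2)$ of $G$ with separator $X\cup\Delta$ such that each $V_i\setminus X$ has at most $\frac23|\peb|$ vertices of $\peb$.
Let $W_i=(B\cup X\cup\Delta)\cap V_i$.
Since $\log d\ge8$, we have $|\peb|\le40\bar x\alpha\sqrt d+\bar x\ell\le\frac54\bar x\ell$.
As $\bar x\ge12$, it follows that
\begin{equation}\label{eq:room}
|W_i\setminus\Delta|\le\tfrac56\bar x\ell+\ell\le\bar x\ell-\ell .
\end{equation}
So $(V_1,W_1)$ and $(V_2,W_2)$ are pieces.
By C1, their tables contain all rows that R4 needs for the input instance and the partition $(\emptyset,X\setminus\Delta,\Delta)$.
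For each request of $\peb$, this call of R4 returns the optimum over the solutions that avoid $\Delta$.
These are exactly the solutions inside $A$.

\paragraph{The remaining splits.}
To compute the table of $(V_i,W_i)$, restrict all bags to $V_i$.
We split from the root down, describing each pair by its first entry.
At a node $u$, we start with $Y_u$.
If $u$ has two children $u_1$ and $u_2$, we first split $Y_u$ into $Y_{u_2}$ and $X_u\cup Y_{u_1}$.
If $u$ has at least one child $u_1$, we split $X_u\cup Y_{u_1}$ into $Y_{u_1}$ and $X_u$.
The sets $Y_{u_j}$ are handled at the children.
Then, starting with $U=X_u$ and as long as $|U|>6$, we pick a vertex $v$ of degree at most five in the planar graph $G[U]$.
We split $U$ into the closed neighbourhood of $v$ in $G[U]$ and the set $U\setminus\{v\}$, and continue with the latter.

Every separator used at $u$ lies in $X_u$.
Every separator used at an ancestor of $u$ meets $Y_u$ only inside $X_u$.
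So each pair $(U,W)$ handled at $u$ satisfies $W\subseteq W_i\cup X_u$, and it is a piece by~\eqref{eq:room}.
The pieces that are not split have at most six vertices and are solved by C3.
All other tables are obtained bottom-up by R4, with the data and the requests supplied by R3 and R2.

\paragraph{Running time.}
A pebble set of the input consists of $\tO(\sqrt d)$ out of $d^{\Oh(1)}$ vertices.
So there are $2^{\tO(\sqrt d)}\log n$ choices of $(\peb,A)$.
A piece $(U,W)$ has at most $2^{\bar x\ell}$ pebble sets and takes $2^{\tO(\sqrt d)}\gamma(d)(|U|+1)^\rho$ time.
A node $u$ has $d^{\Oh(1)}$ pieces, each with at most $|Y_u|$ vertices.
Each bag contributes to $Y_u$ for $\Oh(\log^2n)$ nodes $u$, so
\[
\sum_u|Y_u|^\rho\le n^{\rho-1}\sum_u|Y_u|\le d^{\Oh(1)}n^\rho\log^2n .
\]
The total is $2^{\tO(\sqrt d)}\gamma(d)n^\rho\log^3n$, which also covers the time for Lemma~\ref{lem:cover}.
Lemma~\ref{lem:kammer} adds $\Oh(n^2)$.
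\end{proof}

\section{Applications}

All applications in~\cite[Section~4]{BFG26} invoke the framework with $\rho=2$.
Substituting Theorem~\ref{thm:main} replaces their factor $n^{2.49}$ by $n^2\log^3n$.
We do not repeat the problem-specific arguments.
Instead, we prove Theorem~\ref{thm:cover} and show on one example that it can be used without request variants.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We use Baker's layering~\cite{Bak94}.
Embed $G$, and for each residue modulo $k+1$, delete the layers with this residue.
Each component of what remains lies within $k$ consecutive layers.
Drawing the components side by side thus gives a $k$-outerplanar embedding.
Every set of at most $k$ vertices survives in one of these $k+1$ induced subgraphs.
Apply Lemma~\ref{lem:cover} with $h=k$ to each of them, and for each set $A$ intersect all bags with $A$.
\end{proof}

In \textsc{$k$-Subgraph Scoring}~\cite{BFG26}, the input is a directed graph with positive integer vertex costs, real weights $w$ on vertices and arcs, and reals $\alpha_1,\alpha_2,\alpha_3,\beta$.
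The score of a vertex set $S$ is the sum of the weights of the arcs inside $S$, the arcs leaving $S$, the arcs entering $S$, and the vertices of $S$, multiplied by $\alpha_1$, $\alpha_2$, $\alpha_3$, and $\beta$, respectively.
The task is to maximize the score over the sets of cost exactly $k$.
Special cases include \textsc{Densest $k$-Subgraph} and \textsc{Maximum $(k,n-k)$-Cut}.

\begin{corollary}
On planar graphs, \textsc{$k$-Subgraph Scoring} can be solved in $2^{\Oh(\sqrt k\log^{3/2}k)}n\log^2n$ time.
\end{corollary}

\begin{proof}
Let $w^+(v)$ and $w^-(v)$ be the total weights of the arcs leaving and entering $v$ in the input graph.
The score of $S$ equals
\[
\sum_{v\in S}\bigl(\beta w(v)+\alpha_2w^+(v)+\alpha_3w^-(v)\bigr)+(\alpha_1-\alpha_2-\alpha_3)\sum_{\text{arcs $a$ inside }S}w(a).
\]
This is a sum of fixed weights over the vertices and arcs of $G[S]$.
On a tree decomposition of width $t$ with $\Oh(n)$ nodes, the standard dynamic program maximizes it in $2^{\Oh(t)}k^{\Oh(1)}n$ time.
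Its states are a subset of the bag and the cost used so far.
A set of cost $k$ has at most $k$ vertices, so it suffices to run this program on $G[A]$ for each set $A$ from Theorem~\ref{thm:cover}.
\end{proof}

\section{Conclusion}

The $k$-vertex subsets of a planar graph can be covered by $2^{\tO(\sqrt k)}\log n$ induced subgraphs of treewidth $\Oh(\sqrt{k\log k})$.
This reduces the framework of~\cite{BFG26} to ordinary dynamic programming.
We end with two questions.
The factor $\sqrt{\log k}$ in the treewidth comes only from Lemma~\ref{lem:price}.
\begin{quote}
Does Theorem~\ref{thm:cover} hold with treewidth $\Oh(\sqrt k)$?
\end{quote}
The randomized result of~\cite{MPP26} applies to all graphs that exclude a fixed minor, whereas our proof needs a shallow spanning tree and planar duality.
\begin{quote}
Does Theorem~\ref{thm:cover} extend to $H$-minor-free graphs, possibly with further logarithmic factors?
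\end{quote}

\begin{thebibliography}{99}

\bibitem{AHK12}
S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: a meta-algorithm and applications.
\emph{Theory of Computing} 8, 2012.

\bibitem{Bak94}
B.~S. Baker.
Approximation algorithms for NP-complete problems on planar graphs.
\emph{J. ACM} 41, 1994.

\bibitem{BFG26}
M.~Bentert, F.~V. Fomin, and P.~A. Golovach.
A framework for parameterized subexponential-subcubic-time algorithms for weighted problems in planar graphs.
arXiv:2604.00891, 2026.

\bibitem{Bod98}
H.~L. Bodlaender.
A partial $k$-arboretum of graphs with bounded treewidth.
\emph{Theoret. Comput. Sci.} 209, 1998.

\bibitem{DFHT05}
E.~D. Demaine, F.~V. Fomin, M.~Hajiaghayi, and D.~M. Thilikos.
Subexponential parameterized algorithms on bounded-genus graphs and $H$-minor-free graphs.
\emph{J. ACM} 52, 2005.

\bibitem{DJMMUW20}
V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt, and D.~R. Wood.
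Planar graphs have bounded queue-number.
\emph{J. ACM} 67, 2020.

\bibitem{Dvo20}
Z.~Dvo\v{r}\'ak.
On weighted sublinear separators.
arXiv:2007.11853, 2020.

\bibitem{FLMPPS22}
F.~V. Fomin, D.~Lokshtanov, D.~Marx, Ma.~Pilipczuk, Mi.~Pilipczuk, and S.~Saurabh.
Subexponential parameterized algorithms for planar and apex-minor-free graphs via low treewidth pattern covering.
\emph{SIAM J. Comput.} 51, 2022.

\bibitem{Kam07}
F.~Kammer.
Determining the smallest $k$ such that $G$ is $k$-outerplanar.
In \emph{Proc. ESA}, 2007.

\bibitem{Le26}
H.~Le.
Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$.
arXiv:2611.31072, 2026.

\bibitem{LT79}
R.~J. Lipton and R.~E. Tarjan.
A separator theorem for planar graphs.
\emph{SIAM J. Appl. Math.} 36, 1979.

\bibitem{MP15}
D.~Marx and Mi.~Pilipczuk.
Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams.
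arXiv:1504.05476, 2015.

\bibitem{MPP26}
D.~Marx, Ma.~Pilipczuk, and Mi.~Pilipczuk.
Pattern-sparse tree decompositions in $H$-minor-free graphs.
arXiv:2603.29825, 2026.

\bibitem{Ned20}
J.~Nederlof.
Detecting and counting small patterns in planar graphs in subexponential parameterized time.
In \emph{Proc. STOC}, 2020. arXiv:1904.11285.

\bibitem{PS21}
Mi.~Pilipczuk and S.~Siebertz.
Polynomial bounds for centered colorings on proper minor-closed graph classes.
\emph{J. Combin. Theory Ser. B} 151, 2021.

\end{thebibliography}

\end{document}
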